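\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\teich}{\mathcal{T}}
\DeclareMathOperator{\el}{EL}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{The convexity defect of the Teichm\"uller metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a geodesic with endpoints in a Teichm\"uller ball can leave that ball by a distance of order $\log \xi$, and no more, where $\xi$ is the complex dimension. We also find all the limits of distance functions along Teichm\"uller geodesics as the topology varies. They are described by a single differential inequality, because every holomorphic disk in the Teichm\"uller space of a punctured surface is a limit of Teichm\"uller disks of larger surfaces.
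\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an oriented surface of genus $g$ with $p$ punctures, let $\xi=3g-3+p$ be the complex dimension of its Teichm\"uller space $\teich(S)$, and let $d$ be the Teichm\"uller distance. Define the \emph{convexity defect}
$$
\Delta(S)=\sup\big\{\, d(P,X_t)-\max(d(P,X_s),d(P,X_u)) \,\big\},
$$
where the supremum is over all points $P$, all geodesics $t\mapsto X_t$ and all $s\leq t\leq u$. This is the farthest that a geodesic with endpoints in a ball can travel outside of it. Lenzhen and Rafi \cite{LR} proved that $\Delta(S)$ is finite, and Fortier Bourque and Rafi \cite{FBR} proved that it is positive when $\xi\geq2$. We determine its order of magnitude.

\begin{thm}\label{thm:log}
There is a universal constant $C$ such that whenever $\xi\geq 2$,
$$
\tfrac12\log\xi-C\;\leq\;\Delta(S)\;\leq\;7\log\xi+C .
$$
\end{thm}

The two coefficients do not match. We expect $\frac12$ to be the correct one but do not prove this. Our second theorem describes the shape of the distance function, and not just the height of its bumps. All geodesics have unit speed.

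\begin{thm}\label{thm:profile}
For a continuous function $b:\RR\to\RR$, the following are equivalent:
\begin{enumerate}
\item the function $v=e^{-2b}$ satisfies $v''\leq 4v$ in the sense of distributions;
\item $b$ is a locally uniform limit of functions $t\mapsto d(P,X_t)-r$, where $P$ is a point and $X_t$ is a geodesic in some Teichm\"uller space, and $r$ is a constant.
\end{enumerate}
In \textup{(2)}, one can use any sequence of surfaces with $\xi\to\infty$.
\end{thm}

For smooth $b$ the inequality reads $b''\geq-2(1-(b')^2)$. Busemann functions in the hyperbolic plane of curvature $-4$ satisfy $b''=2(1-(b')^2)$, so a large Teichm\"uller ball can be almost as concave as the \emph{outside} of a horoball. The reason is that Teichm\"uller disks of large surfaces, seen from a fixed subsurface, are as flexible as arbitrary holomorphic maps from the unit disk $\DD$.

\begin{thm}\label{thm:universal}
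Let $Y$ be a finite disjoint union of hyperbolic Riemann surfaces of finite type, each with at least one puncture. Let $f:\DD\to\teich(Y)$ be holomorphic, let $\eps>0$ and let $r<1$. There is a holomorphic map $\hat f:\DD\to\teich(Y)$, within $\eps$ of $f$ on $\{|\lambda|\leq r\}$, with the following property. If $\xi(S)$ is large enough and the genus of $S$ is at least the total genus of $Y$, then $Y$ embeds in $S$ and there are Teichm\"uller disks $\tau_n:\DD\to\teich(S)$ such that $\tau_n(\lambda)$ converges conformally to $\hat f(\lambda)$ for every $\lambda$.
\end{thm}

Conformal convergence is recalled in Section \ref{sec:prelim}. It follows that a Teichm\"uller geodesic can trace out any prescribed path in the Teichm\"uller space of a subsurface, to any accuracy (Corollary \ref{cor:path}).

\subsection*{Motivation}

Kravetz \cite{Kravetz} claimed that the Teichm\"uller metric is non-positively curved in the sense of Busemann, which would have made the distance to a point convex along geodesics. Masur \cite{Masur} disproved the claim about curvature, and \cite{FBR} disproved the convexity of balls. One is left to ask how much convexity is true.

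The lower bound on $\Delta(S)$ obtained in \cite{FBR} does not grow with $\xi$. It was thus conceivable that balls are quasi-convex with a universal constant, just as curve graphs are hyperbolic with a universal constant \cite{Bowditch}. Theorem \ref{thm:log} rules this out, yet shows that the loss is only logarithmic. Theorem \ref{thm:profile} says that one elementary inequality is all the convexity that holds for every surface and every radius.

\subsection*{Sketch of proof}

On a subsurface, a degenerating sequence of integrable quadratic differentials can converge to a differential $q$ with poles of high order. By Runge's theorem, the Beltrami coefficient $\bar q/|q|$ can be close in measure to any $\mu$ with $|\mu|=1$. By Herglotz's theorem, making $\mu$ oscillate in thin parallel layers turns the linear family $\lambda\mu$ into an arbitrary holomorphic family. This gives Theorem \ref{thm:universal}, and Theorem \ref{thm:profile} follows by applying it to a union of four-times-punctured spheres.

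For the lower bound in Theorem \ref{thm:log}, we take a horizontal curve that crosses a round annulus of large modulus. The Teichm\"uller flow brings a zero of order $N$ to the center of the annulus, which divides its modulus by about $N/2$. The extremal length of the curve drops by the same factor.

For the upper bound, we estimate the intersection number of two simple closed curves. When a simple flat geodesic $\alpha$ returns to a transversal, it closes up into a loop $\kappa$ that $\alpha$ has to cross, and only polynomially many loops arise in this way. A conformal metric concentrated near $\kappa$ detects the horizontal part of $\alpha$ at all later times and its vertical part at all earlier times.

\subsection*{Related results}

The splitting into horizontal and vertical parts is the main idea of \cite{LR}. That proof goes through the thick-thin estimates of \cite{Minsky} and \cite{RafiTT}, and gives no explicit dependence on the topology. Ours uses neither these estimates nor hyperbolic geometry. The theorem of Lenzhen and Rafi was recently extended to energies of harmonic maps \cite{KWZ}, again with constants depending on the surface. Sagman \cite{Sagman} showed that no Riemannian metric makes all extremal length functions convex.

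Rafi \cite{RafiH} proved that Teichm\"uller geodesics do not backtrack in the curve complex of any subsurface, up to an error depending on $S$. Corollary \ref{cor:path} shows that the conformal structure of a fixed subsurface can backtrack arbitrarily as $S$ grows.

We take from \cite{FBR} the passage from balls to extremal length and the use of conformal limits. The layering construction comes from the theory of composite materials, where laminates are used to realize prescribed conductivity functions \cite{CM}, \cite{Milton}.

\subsection*{Organization}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:horo} relates distance functions to extremal length. Theorem \ref{thm:universal} is proved in Section \ref{sec:disks}. Section \ref{sec:examples} contains the examples needed for Theorem \ref{thm:profile} and for the lower bound in Theorem \ref{thm:log}. The upper bound is proved in Section \ref{sec:upper}, which is independent of Sections \ref{sec:horo} to \ref{sec:examples}.

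\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\leq CB$ for a universal constant $C$.

\subsection*{Teichm\"uller disks}

Let $Y$ be a hyperbolic Riemann surface of finite type and write $[\mu]\in\teich(Y)$ for the point determined by a Beltrami coefficient $\mu$. If $q\neq0$ is a quadratic differential which is holomorphic on $Y$ and meromorphic at the punctures, we set
$$
f_q(\lambda)=[\,\lambda\,\bar q/|q|\,],\qquad\lambda\in\DD .
$$
This is the complex structure obtained by applying $w\mapsto w+\lambda\bar w$ to the half-translation charts of $q$. When $q$ is integrable, $f_q$ is a \emph{Teichm\"uller disk} and $t\mapsto f_q(\tanh t)$ is the geodesic given by the maps $x+iy\mapsto e^tx+ie^{-t}y$. Every geodesic is of this form. When $q$ has poles of higher order, $f_q$ is merely a holomorphic map.

If $Y$ is disconnected, $\teich(Y)$ is the product of the Teichm\"uller spaces of its components, with the sup metric, and $f_q$ is defined componentwise.

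\subsection*{Extremal length}

The extremal length $\el(\alpha,X)$ of an essential simple closed curve is the supremum of $\ell_\rho(\alpha)^2/\area(\rho)$ over conformal metrics $\rho$ on $X$, where $\ell_\rho(\alpha)$ is the infimal length in the homotopy class. It is also the minimum of $\el(A)$ over embedded cylinders $A\subset X$ homotopic to $\alpha$. Here $\el(A)$ is the reciprocal of the modulus of $A$, or equivalently the least Dirichlet energy of a function going from $0$ to $1$ across $A$.

Extremal length extends continuously to measured foliations, and
\begin{equation}\label{eq:kerckhoff}
e^{2d(X,X')}=\sup_\alpha\frac{\el(\alpha,X')}{\el(\alpha,X)},
\qquad
\el(F,X)=\sup_{G\neq0}\frac{i(F,G)^2}{\el(G,X)},
\end{equation}
where $\alpha$ ranges over simple closed curves and $G$ over measured foliations \cite{Kerckhoff}, \cite{GM}.

\subsection*{Conformal convergence}

Suppose that $Y$ is identified with a union of components of the complement of a multicurve in $S$. A sequence $X_n\in\teich(S)$ \emph{converges conformally} to $Y'\in\teich(Y)$ if there are nested subsurfaces exhausting $Y'$ which admit $K_n$--quasiconformal embeddings into $X_n$, homotopic to the inclusion, with $K_n\to1$.

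\begin{thm}[{\cite[Theorem 4.3]{FBR}}]\label{thm:conv}
If $X_n$ converges conformally to $Y'$, then $\el(\alpha,X_n)\to\el(\alpha,Y')$ for every essential simple closed curve $\alpha$ in $Y$.
\end{thm}

\section{Horoballs}\label{sec:horo}

The distance to a suitable remote point records the extremal lengths of a given set of disjoint curves. For one curve this is the description of horoballs in \cite[Lemma 3.3]{FBR}. See \cite{Kerckhoff} and \cite{Walsh} for exact asymptotics.

\begin{lem}\label{lem:graft}
Let $\alpha_1,\dots,\alpha_k$ be the components of a multicurve in $S$. There are points $P_m\in\teich(S)$ such that for every $X\in\teich(S)$ and all disjoint cylinders $A_j\subset X$ homotopic to $\alpha_j$,
$$
\max_j\el(\alpha_j,X)\leq\liminf_{m\to\infty}\frac{e^{2d(P_m,X)}}{m}\leq\limsup_{m\to\infty}\frac{e^{2d(P_m,X)}}{m}\leq\max_j\el(A_j).
$$
\end{lem}

\begin{proof}
Choose $P_1$ containing disjoint closed cylinders $B_j$ of modulus $1$, with analytic boundary and homotopic to $\alpha_j$. Obtain $P_m$ by stretching each $B_j$ to modulus $m$. Then $\el(\alpha_j,P_m)\leq1/m$, and the first inequality follows from \eqref{eq:kerckhoff}.

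For the last one, take closed straight subcylinders $A_j'\subset A_j$ and a marking-preserving quasiconformal map $X\to P_1$ which sends $A_j'$ linearly onto $B_j$. Compose it with the stretch $P_1\to P_m$. For large $m$ the dilatation is $m\el(A_j')$ on $A_j'$, and elsewhere it does not depend on $m$. Now let $A_j'$ exhaust $A_j$.
\end{proof}

When $k=1$ we can take $A_1$ to be extremal, so that $e^{2d(P_m,X)}/m\to\el(\alpha_1,X)$. Together with \eqref{eq:kerckhoff}, this shows that $e^{2\Delta(S)}$ is the least constant $K$ for which
\begin{equation}\label{eq:K}
\el(\alpha,X_t)\leq K\max\big(\el(\alpha,X_s),\el(\alpha,X_u)\big)
\end{equation}
holds for all simple closed curves, all geodesics and all $s\leq t\leq u$.

We now turn to the inequality in Theorem \ref{thm:profile}. Let $\mathcal V$ be the set of continuous functions $v:\RR\to(0,\infty)$ with $v''\leq4v$. The substitution $s=e^{4t}$ shows that $v\in\mathcal V$ if and only if $e^{2t}v(t)$ is a concave function of $s\in(0,\infty)$. A positive concave function on $(0,\infty)$ is an infimum of affine functions with non-negative coefficients. Hence $\mathcal V$ consists of the positive infima of functions
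\begin{equation}\label{eq:basic}
ae^{2t}+a'e^{-2t},\qquad a,a'\geq0 .
\end{equation}

\begin{lem}\label{lem:necessary}
For every point $P$ and every geodesic $X_t$, the function $e^{-2d(P,X_t)}$ belongs to $\mathcal V$.
\end{lem}

\begin{proof}
Fix a curve $\alpha$ and a time $t_0$. Let $u$ be the function of least energy across the extremal cylinder of $\alpha$ in $X_{t_0}$. In the flat coordinates of the geodesic, the energy of $u$ at time $t$ is $\int(e^{-2t}u_x^2+e^{2t}u_y^2)$. This has the form \eqref{eq:basic}, bounds $\el(\alpha,X_t)$ from above, and equals it at $t_0$. Thus $\el(\alpha,X_t)$ is an infimum of functions \eqref{eq:basic}. So is $e^{-2d(P,X_t)}=\inf_\alpha\el(\alpha,X_t)/\el(\alpha,P)$.
\end{proof}

\section{Teichm\"uller disks under pinching}\label{sec:disks}

We first show that allowing poles of high order removes all the rigidity of Teichm\"uller disks.

\begin{thm}\label{thm:dense}
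Let $Y$ be a connected hyperbolic Riemann surface of finite type with at least one puncture. Every holomorphic map $f:\DD\to\teich(Y)$ with $f(0)=Y$ is a locally uniform limit of maps $f_q$.
\end{thm}

\begin{proof}
Let $\mathcal D$ be the closure of the set of maps $f_q$. Holomorphic maps $\DD\to\teich(Y)$ are equicontinuous by the Schwarz lemma, so it is enough to check convergence pointwise. Recall that if $\|\mu_n\|_\infty\leq k<1$ and the normalized solutions of the Beltrami equations on the universal cover converge locally uniformly to the solution for $\mu$, then $[\mu_n]\to[\mu]$. This happens in particular when $\mu_n\to\mu$ in measure, for the hyperbolic area on $Y$.

\begin{claim}\label{claim:runge}
If $|\mu|=1$ almost everywhere, then $\lambda\mapsto[\lambda\mu]$ belongs to $\mathcal D$.
\end{claim}

\begin{proof}[Proof of claim]
Fix a differential $q_0\neq0$ which is holomorphic on $Y$ and meromorphic at the punctures. By the Lebesgue differentiation and Vitali covering theorems, there are finitely many disjoint closed coordinate disks $D_j$, avoiding the zeros of $q_0$ and covering all but a small measure of $Y$, on whose union $\mu$ is close in measure to $u_j\,d\bar z/dz$ for constants $u_j$ of modulus $1$.

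The complement of these disks is connected. By Runge's theorem on a compact Riemann surface \cite{Royden}, there is a meromorphic function $h$, with poles only at one puncture, which is uniformly close to $\bar u_j\,dz^2/q_0$ on each $D_j$. For $q=hq_0$, the coefficient $\bar q/|q|$ is close to $\mu$ in measure.
\end{proof}

\begin{claim}\label{claim:laminate}
Let $Q_j$ be finitely many disjoint closed coordinate squares and let $\varphi_j:\DD\to\DD$ be holomorphic with $\varphi_j(0)=0$. Let $\nu_\lambda$ be equal to $\varphi_j(\lambda)\,d\bar z/dz$ on $Q_j$ and to $\lambda\mu$ elsewhere, where $|\mu|=1$. Then $\lambda\mapsto[\nu_\lambda]$ belongs to $\mathcal D$.
\end{claim}

\begin{proof}[Proof of claim]
Consider one square and drop the index. By Herglotz's theorem, there is a measurable $1$--periodic function $u$ from $\RR$ to the unit circle such that
$$
\frac{1+\varphi(\lambda)}{1-\varphi(\lambda)}=\int_0^1H_\lambda(s)\,ds,
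\qquad\text{where}\qquad H_\lambda(s)=\frac{1+\lambda u(s)}{1-\lambda u(s)} .
$$
Let $\mu_n(x+iy)=u(nx)\,d\bar z/dz$ on the square. Do the same on every square and let $\mu_n=\mu$ elsewhere. Then $|\mu_n|=1$.

Fix $\lambda$. Since $H_\lambda$ is bounded and its real part is bounded away from zero, the map
$$
F_n(x+iy)=\int_0^xH_\lambda(ns)\,ds+iy
$$
is a bi-Lipschitz homeomorphism of the plane. Its Beltrami coefficient is $(H_\lambda(nx)-1)/(H_\lambda(nx)+1)=\lambda u(nx)$. As $n\to\infty$, it converges uniformly to the linear map $F=\frac{1+\varphi(\lambda)}{1-\varphi(\lambda)}\,x+iy$, whose coefficient is $\varphi(\lambda)$.

Let $w_n$ be the normalized solution for $\lambda\mu_n$ on the universal cover of $Y$, and let $w$ be a subsequential limit. On each lift of the square, $w_n\circ F_n^{-1}$ is conformal, hence so is $w\circ F^{-1}$. Away from the squares, $w\circ w_1^{-1}$ is conformal for the same reason. Therefore $w$ has coefficient $\nu_\lambda$, and $[\lambda\mu_n]\to[\nu_\lambda]$. We conclude by Claim \ref{claim:runge}.
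\end{proof}

Now let $f$ be arbitrary. By the lifting theorem of Earle, Kra and Krushkal \cite{EKK}, we can write $f(\lambda)=[\mu_\lambda]$, where $\lambda\mapsto\mu_\lambda$ is a holomorphic map into the unit ball of Beltrami coefficients and $\mu_0=0$. Cover all but a small measure of $Y$ by disjoint coordinate squares taken from a fine grid, and let $\varphi_j(\lambda)$ be the average of $\mu_\lambda$ over the $j$--th square. As the grid is refined, the families $\nu_\lambda$ of Claim \ref{claim:laminate} converge to $\mu_\lambda$ in measure for each $\lambda$. Thus $f\in\mathcal D$.
\end{proof}

The next step is to trade the poles for topology.

\begin{lem}\label{lem:close}
Let $Y$ be as in Theorem \ref{thm:universal}, of total genus $g_Y$. Let $q$ be holomorphic and non-zero on each component and meromorphic at the punctures. There is a number
$$
m\lesssim\sum_{\text{punctures }z}\big(1+|\operatorname{ord}_zq|\big)
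$$
such that if $g\geq g_Y$ and $g-g_Y+p\geq m$, then $Y$ embeds in $S$ and there are Teichm\"uller disks $\tau_n:\DD\to\teich(S)$ with $\tau_n(\lambda)$ converging conformally to $f_q(\lambda)$ for every $\lambda$.
\end{lem}

\begin{proof}
Near a puncture where $q$ has order $k$, the flat structure is a cone of angle $(k+2)\pi$ if $k\geq-1$, a half-infinite cylinder if $k=-2$, and a cycle of $-k-2$ half-planes if $k\leq-3$ \cite[\S\S6--7]{Strebel}. In each case, the puncture has arbitrarily small neighborhoods bounded by a polygon with $O(1+|k|)$ sides. Removing such neighborhoods gives compact subsurfaces $Y_n$ exhausting $Y$. We may assume that each boundary polygon has a horizontal side and that its number of sides does not depend on $n$.

Join the components of $Y_n$ in a chain by gluing short horizontal boundary segments of equal length. Then subdivide sides so that each boundary polygon of the resulting surface has at least three sides and a vertex of interior angle $\pi$. Let $m$ be the total number of sides.

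Given $S$, subdivide further until there are $g-g_Y+p$ sides. Fold $p$ of them in half and remove the fold points. Cut each of the others into four equal segments, and glue these by half-turns in the pattern $ABA^{-1}B^{-1}$ to create a handle. All the vertices of a boundary polygon become one point. Its cone angle is a multiple of $\pi$ larger than $\pi$, so we obtain a half-translation surface $\Phi_n$ of finite area homeomorphic to $S$.

Each component of the complement of the interior of $Y_n$ carries at least three handles or punctures in total. So $Y$ is cut out of $S$ by a multicurve. If we use the same gluing pattern for all $n$, we can mark $\Phi_n$ so that the inclusion of the interior of $Y_n$ is homotopic to a fixed embedding. This inclusion respects half-translation charts. It is therefore conformal from $f_q(\lambda)$ to the point $\tau_n(\lambda)$ on the Teichm\"uller disk of $\Phi_n$.
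\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Use $f(0)$ as the base point. Apply Theorem \ref{thm:dense} to each component to get $\hat f=f_q$, then apply Lemma \ref{lem:close}, noting that $g+p\geq\xi/3$.
\end{proof}

\begin{cor}\label{cor:path}
Let $\gamma:[0,1]\to\teich(Y)$ be any continuous path and let $\eps>0$. For $S$ as in Theorem \ref{thm:universal}, there are geodesic segments in $\teich(S)$ which, after reparametrization, converge conformally to a path within $\eps$ of $\gamma$.
\end{cor}

\begin{proof}
Realize $\teich(Y)$ as a domain in $\CC^n$ and approximate $\gamma$ by a polynomial path. This polynomial sends a thin ellipse around $[0,1]$ into $\teich(Y)$. Precompose it with a Riemann map from $\DD$ to the ellipse which preserves the real axis, and apply Theorem \ref{thm:universal}.
\end{proof}

\section{The examples}\label{sec:examples}

\subsection{Prescribing the distance function}

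\begin{proof}[Proof of Theorem \ref{thm:profile}]
Lemma \ref{lem:necessary} shows that (2) implies (1). Conversely, suppose that $v=e^{-2b}\in\mathcal V$, and fix a compact interval $I$ and $\eps>0$. There are finitely many functions $v_j=a_je^{2t}+a_j'e^{-2t}$ of the form \eqref{eq:basic} such that $v\leq\min_jv_j\leq e^\eps v$ on $I$.

For each $j$, take a four-times-punctured sphere $Y_j$ and a simple closed curve $\alpha_j$ in it. Identify $\teich(Y_j)$ with the upper half-plane in such a way that $\el(\alpha_j,z)=1/\im z$. Define
$$
f_j(\lambda)=a_jz-\frac{a_j'}{z},\qquad\text{where}\quad z=i\,\frac{1+\lambda}{1-\lambda}.
$$
This is a holomorphic map $\DD\to\teich(Y_j)$, and $\el(\alpha_j,f_j(\tanh t))=1/v_j(t)$.

Apply Theorem \ref{thm:universal} to $Y=\sqcup_jY_j$, which has genus zero. If $\xi(S)$ is large enough, we get geodesics $X^n_t=\tau_n(\tanh t)$ whose conformal limit is within $\eps$ of $(f_j(\tanh t))_j$ for $t\in I$. Let $t$ range over a finite $\eps$--dense subset of $I$ and take $n$ large. By Theorem \ref{thm:conv},
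$$
\el(\alpha_j,X^n_t)\geq e^{-3\eps}/v_j(t).
$$
Shrinking the extremal cylinders in the limit slightly and embedding them in $X^n_t$ gives disjoint cylinders $A_j$ with $\el(A_j)\leq e^{3\eps}/v_j(t)$. By Lemma \ref{lem:graft}, if $m$ is large then
$$
\big|d(P_m,X_t^n)-\tfrac12\log m-b(t)\big|\leq3\eps
$$
for these values of $t$. Both $d(P_m,X^n_t)$ and $b(t)$ are $1$--Lipschitz, the latter because the functions $\frac12\log(ae^{2t}+a'e^{-2t})$ are. So the error is at most $5\eps$ on all of $I$.
\end{proof}

\subsection{A zero of high order}\label{sec:lower}

Let $N\geq1$. The plane with the differential $q=z^Ndz^2$ is a flat cone made of $N+2$ half-planes glued along horizontal rays. Identify one of them with $\{\im w\leq0\}$, with the apex at $0$. Given a large number $L$, remove the three points
$$
w_1=1-iL,\qquad w_2=L-iL,\qquad w_3=-1-i(L+1)
$$
to obtain a four-times-punctured sphere $Y$. Let $\alpha$ be the curve surrounding the segment $[w_1,w_2]$ and let $Y_t=f_q(\tanh t)$. Up to scale, $Y_t$ is the same cone with the imaginary parts of the $w_j$ multiplied by $e^{-2t}$.

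\begin{lem}\label{lem:bump}
If $L$ is large enough, then there are times $s<0<u$ with
$$
\el(\alpha,Y_0)>\frac N2\max\big(\el(\alpha,Y_s),\el(\alpha,Y_u)\big).
$$
\end{lem}

\begin{proof}
At time $0$, the round annulus $3<|w-w_1|<L-1$ lies in the lower half-plane and separates $w_1$ and $w_3$ from $w_2$ and $\infty$. Every curve homotopic to $\alpha$ crosses it twice, so
$$
\el(\alpha,Y_0)\geq\frac2\pi\log\frac{L-1}3 .
$$

As $t\to-\infty$, the segment $[w_1,w_2]$ keeps its length, while its distance to $w_3$ and to the boundary of the half-plane tends to infinity. Hence $\el(\alpha,Y_t)\to0$.

As $t\to+\infty$, the three points converge to $1$, $L$ and $-1$. Let $\theta=2/(N+2)$. In the conformal coordinate $\zeta=w^\theta$ on the cone, the limiting points are $1$, $L^\theta$ and $e^{-i\pi\theta}$. The complement of the two arcs
$$
I=[1,L^\theta]\qquad\text{and}\qquad J=[e^{-i\pi\theta},0]\cup(-\infty,0]
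$$
is a cylinder homotopic to $\alpha$. On the annulus $2\leq|\zeta|\leq L^\theta$, the function $|\arg\zeta|/\pi$ is $0$ on $I$ and $1$ on $J$, and has energy at most $\frac2\pi\theta\log L$. It extends to the two complementary disks, with these values on $I$ and $J$, at a cost in energy that depends only on $N$. Therefore
$$
\lim_{t\to+\infty}\el(\alpha,Y_t)\leq\frac2\pi\,\theta\log L+O_N(1).
$$
Since $1/\theta>N/2$, the lemma follows.
\end{proof}

The orders of $q$ at the punctures of $Y$ are $0$, $0$, $0$ and $-N-4$. So if $\xi(S)$ is large, Lemma \ref{lem:close} applies with some $N\gtrsim\xi$. By Theorem \ref{thm:conv}, the inequality of Lemma \ref{lem:bump} holds along a geodesic in $\teich(S)$. Then \eqref{eq:K} gives $e^{2\Delta(S)}\geq N/2$, which is the lower bound in Theorem \ref{thm:log}.

\section{The upper bound}\label{sec:upper}

Until Section \ref{sec:punctures}, the surface $S$ is closed of genus $g\geq2$.

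\begin{thm}\label{thm:upper}
If $X_-$, $X_0$ and $X_+$ lie in that order on a geodesic, then every measured foliation $F$ satisfies
$$
\el(F,X_0)\lesssim g^{14}\big(\el(F,X_-)+\el(F,X_+)\big).
$$
\end{thm}

Let $\Phi$ be the half-translation structure on $X_0$ which generates the geodesic, and let $\Sigma$ be its set of cone points. The surfaces $X_0$, $X_+$ and $X_-$ are conformal to the flat metrics
$$
dx^2+dy^2,\qquad dx^2+a_+^2dy^2\qquad\text{and}\qquad a_-^2dx^2+dy^2
$$
on $\Phi$, for some $a_\pm\in(0,1]$. Write $d_0$, $d_+$ and $d_-$ for the corresponding distances on $\Phi$ and on its universal cover $\wt\Phi$. Lengths and distances refer to $d_0$ unless we say otherwise.

The three metrics on $\wt\Phi$ are $\mathrm{CAT}(0)$. They have the same geodesics, since a path is geodesic exactly when it is straight away from the cone points and makes an angle of at least $\pi$ on both sides at each cone point. Moreover,
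\begin{equation}\label{eq:split}
d_\pm\leq d_0\leq d_++d_- .
\end{equation}
The cone angles add up to at most $12\pi(g-1)$, so in each of the three metrics
\begin{equation}\label{eq:area}
\text{the $r$--neighborhood of $\Sigma$ in $\Phi$ has area at most $6\pi gr^2$.}
\end{equation}
For a simple closed curve $\alpha$, we put
$$
\E(\alpha)=\sqrt{\el(\alpha,X_-)+\el(\alpha,X_+)} .
$$
We represent $\alpha$ by a flat geodesic and denote a lift of it by $\wt\alpha$. Two geodesics in $\wt\Phi$ \emph{cross} if their endpoints on the circle at infinity are linked.

\subsection{Strips}

Let $\kappa$ be a primitive closed curve, not necessarily simple, of flat length $c$. If $\gamma\in\pi_1(S)$ represents $\kappa$, the union of the geodesics invariant under $\gamma$ is a closed convex set $C$ isometric to $\RR\times[0,h]$ for some $h\geq0$. We call the translates of $C$ the \emph{strips} of $\kappa$. Distinct strips have no endpoint at infinity in common. If $h>0$, they cover a maximal cylinder and have disjoint interiors.

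The complement of $C$ consists of two open half-planes, its \emph{sides}. The \emph{excess} at a boundary point of a side is the angle on that side minus $\pi$. The total excess over one period is a multiple of $\pi$ because the holonomy is $\pm1$. It is not zero because $C$ cannot be widened. So it is at least $\pi$, and in particular every period of $\partial C$ contains a cone point.

An \emph{entry point} for $x\notin C$ is the first point of $C$ on some geodesic from $x$ to $C$. The points of $C$ nearest to $x$ for $d_0$, $d_+$ and $d_-$ are examples. This notion does not depend on the metric, which is what lets us compare different times.

\begin{lem}\label{lem:entry}
If the geodesic $[x,x']$ misses $C$ (possibly $x=x'$), then any entry points $y$ for $x$ and $y'$ for $x'$ are within $2c$ of each other. Moreover, $d_0(x,\gamma^kx)\geq2\,d_0(x,C)$ for all $x$ and all $k\neq0$.
\end{lem}

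\begin{proof}
Suppose that $y\neq y'$. The segment $[y,y']$, together with subsegments of $[x,y]$, $[x',y']$ and possibly $[x,x']$, bounds an embedded triangle or quadrilateral outside $C$. Let $\theta$ and $\theta'$ be its angles at $y$ and $y'$. There are at most two other corners, and each of them turns by less than $\pi$. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:GB}
\theta+\theta'+\big(\text{total excess strictly between $y$ and $y'$}\big)<2\pi .
\end{equation}
Hence the open segment from $y$ to $y'$ does not contain two full periods.

Now suppose that $[x,\gamma^kx]$ misses $C$, and take $x'=\gamma^kx$ and $y'=\gamma^ky$. Then $\theta+\theta'$ is the whole angle outside $C$ at $y$. The left-hand side of \eqref{eq:GB} is thus $\pi$ plus the excess of $|k|$ periods, a contradiction. So $[x,\gamma^kx]$ meets $C$, and its length is at least $2\,d_0(x,C)$.
\end{proof}

\subsection{Two conformal metrics}

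For $j=1,2$, let $R_j$ be the infimal distance from $C$ to another strip of $\kappa$ with an endpoint at infinity on the $j$--th side of $C$. Set
$$
R=\max(c,R_1,R_2)\qquad\text{and}\qquad M=1+\frac hc+\log\frac Rc .
$$
The number $M$ plays the role of the modulus of $\kappa$. Let $Z$ denote the union of the strips of $\kappa$, or its image in $\Phi$. Define a conformal metric $\rho_\pm$ on $X_\pm$ by multiplying the length element of $d_\pm$ by
$$
\frac1{\max(c,d_\pm(\cdot,Z))}\quad\text{where }d_\pm(\cdot,Z)\leq3R,\qquad\text{and by $0$ elsewhere.}
$$
The set $Z\subset\Phi$ has area at most $hc$, and the rest of its $r$--neighborhood lies within $r+c$ of $\Sigma$. Summing \eqref{eq:area} over dyadic values of $r$ gives $\area(\rho_\pm)\lesssim gM$. Therefore
\begin{equation}\label{eq:test}
\ell_{\rho_+}(\alpha)+\ell_{\rho_-}(\alpha)\lesssim\sqrt{gM}\,\E(\alpha).
\end{equation}

\begin{lem}\label{lem:proj}
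Let $\pi_\pm:\wt\Phi\to C$ be the nearest point projection for $d_\pm$. If a path $\omega$ from $x$ to $x'$ has $\rho_\pm$--length $\ell$, then
$$
d_\pm(\pi_\pm x,\pi_\pm x')\lesssim c\,(1+\ell).
$$
\end{lem}

\begin{proof}
After subdividing $\omega$, it suffices to prove the bound $6c$ when $\ell\leq1/4$.

Suppose first that $\omega$ contains a point $z$ with $d_\pm(z,Z)\leq2R$, and let $r=\max(c,d_\pm(z,Z))$. On the $d_\pm$--ball of radius $r/2$ about $z$, the density of $\rho_\pm$ is at least $2/(3r)$. So $\omega$ stays in this ball, which is convex. If the ball misses $C$, we apply Lemma \ref{lem:entry}. If it meets $C$, then $r=c$ and we use the fact that $\pi_\pm$ is $1$--Lipschitz.

Suppose now that $\omega$ stays farther than $2R$ from $Z$. It then lies in one side $H$ of $C$. Choose a strip $C'$ within $2R$ of $C$ with an endpoint on that side. If $C'$ misses $C$, let $V$ be a shortest segment from $C$ to $C'$ followed by a geodesic ray in $C'$. If $C'$ meets $C$, let $V$ be a geodesic ray in $C'$ which leaves $C$ into $H$. In both cases $V$ is a proper ray which starts at a point $y\in\partial H$, lies in $H$ afterwards, and stays within $2R$ of $Z$. By Lemma \ref{lem:entry}, every entry point for a point of $V$ is within $2c$ of $y$.

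If $\pi_\pm x$ and $\pi_\pm x'$ were more than $6c$ apart, some $\gamma^ky$ would lie between them and more than $2c$ from both. The ray $\gamma^kV$ would then meet the path $[\pi_\pm x,x]\cup\omega\cup[x',\pi_\pm x']$. It cannot meet the two segments, because of the location of its entry points. It cannot meet $\omega$, which is too far from $Z$. This is a contradiction.
\end{proof}

A strip $C$ is \emph{crossed} by $\wt\alpha$ if it separates the endpoints of $\wt\alpha$. In that case $\sigma(C)=\wt\alpha\cap C$ is a compact segment, possibly a point, of length $|\sigma(C)|$. There are $i(\alpha,\kappa)$ crossed strips per period of $\wt\alpha$.

\begin{lem}\label{lem:sum}
Let $L\geq20c$. Let $\mathcal F$ be a family of crossed strips of $\kappa$ whose segments lie in $n$ consecutive periods of $\wt\alpha$ and are pairwise at least $L$ apart. Then
$$
\sum_{C\in\mathcal F}\left(\frac{|\sigma(C)|}c+1+\log\frac{\min(L,R)}c\right)\lesssim n\sqrt{gM}\,\E(\alpha)+o(n)
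$$
as $n\to\infty$, uniformly in $\mathcal F$.
\end{lem}

\begin{proof}
Let $C$ and $C'$ be consecutive members of $\mathcal F$, and let $y\in\sigma(C)$ and $y'\in\sigma(C')$ be the endpoints facing each other. Then $y$ is an entry point into $C$ for $y'$, and vice versa. Lemma \ref{lem:entry} gives $d_0(y,C')\geq L-2c$. If $C'$ met $C$, a geodesic in $C'$ from $y'$ to $C$ would enter $C$ within $2c$ of $y$, which is impossible. So the two strips are disjoint.

By Lemma \ref{lem:entry} again, all entry points into $C$ for points of $C'$ are within $2c$ of $y$, and symmetrically. Hence $d_\pm(C,C')\geq d_\pm(y,y')-4c$. By \eqref{eq:split}, this is at least $L/4$ for one of the two signs. For that sign, every path from $C$ to $C'$ has $\rho_\pm$--length at least
\begin{equation}\label{eq:gap}
\int_0^{\min(L/4,R)}\frac{dr}{\max(c,r)}\gtrsim1+\log\frac{\min(L,R)}c .
\end{equation}

Let $\omega_+$ and $\omega_-$ be lifts, at bounded distance from $\wt\alpha$, of any two closed curves homotopic to $\alpha$. Each member of $\mathcal F$ separates the earlier ones from the later ones. So the times at which $\omega_\pm$ first hits these strips occur in order, and they span at most $n+O(1)$ periods.

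Consider three consecutive strips $C^-$, $C$, $C^+$ and the subpath of $\omega_\pm$ between its first hits of $C^-$ and $C^+$. Let $\ell_\pm$ be its $\rho_\pm$--length. The endpoints of this subpath project to within $2c$ of the two endpoints of $\sigma(C)$. Applying Lemma \ref{lem:proj} for both signs and using \eqref{eq:split}, we get
$$
|\sigma(C)|/c\lesssim1+\ell_++\ell_- .
$$
By \eqref{eq:gap}, the sum $\ell_++\ell_-$ also dominates $1+\log(\min(L,R)/c)$. Add these inequalities over all $C$ but the first and the last. Each part of $\omega_\pm$ is used at most twice. Taking $\omega_\pm$ nearly shortest for $\rho_\pm$ and applying \eqref{eq:test} finishes the proof.
\end{proof}

Let $U(\alpha,\kappa)$ be the length, per period, of the set of points of $\wt\alpha$ within $3c$ of some segment $\sigma(C)$. Let $T(\alpha,\kappa)$ be the sum of $|\sigma(C)|/c$ over the crossed strips in one period. We call $\kappa$ \emph{thin} if $M>100$.

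\begin{lem}\label{lem:counts}
For every $\kappa$ we have $U(\alpha,\kappa)\lesssim c\sqrt{gM}\,\E(\alpha)$. If $\kappa$ is thin, then
$$
T(\alpha,\kappa)\lesssim\sqrt{gM}\,\E(\alpha)\qquad\text{and}\qquad i(\alpha,\kappa)\lesssim\sqrt{g/M}\,\E(\alpha).
$$
There are at most $3g-3$ thin curves.
\end{lem}

\begin{proof}
Thicken the segments in $n$ periods by $10c$ at both ends. Some disjoint subfamily of these intervals has at least a third of the length of their union. Apply Lemma \ref{lem:sum} to it with $L=20c$, divide by $n$ and let $n\to\infty$. This gives the first estimate.

Let $\kappa$ be thin. Suppose that $h/c\geq\log(R/c)$, so that $h/c\geq M/3$. The segments $\sigma(C)$ have disjoint interiors and length at least $h$. Thus $M\,i(\alpha,\kappa)\lesssim T(\alpha,\kappa)\leq U(\alpha,\kappa)/c$, as required.

Otherwise $\log(R/c)\geq M/3$, and we may assume that $R=R_1$. No two strips of $\kappa$ cross. So among any three crossed strips, one separates the other two at infinity. One of those two lies on its first side, hence at distance at least $R$ from it. It follows that no point of $\wt\alpha$ is within $R/3$ of three segments. The segments can therefore be split into two families, each with gaps of at least $R/2$. Lemma \ref{lem:sum} with $L=R/2$ gives $T(\alpha,\kappa)+M\,i(\alpha,\kappa)\lesssim\sqrt{gM}\,\E(\alpha)$.

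Finally, let $\kappa'$ be any closed curve that crosses the thin curve $\kappa$. The same observations apply to the strips crossed by an axis of $\kappa'$. They show that $\kappa'$ has length at least $h$ in the first case and at least $R/2$ in the second. Thus $\kappa'$ is strictly longer than $\kappa$. Consequently thin curves are simple and pairwise disjoint.
\end{proof}

\subsection{Counting intersections}

Let $\alpha$ and $\beta$ be simple closed curves which are not thin. A point of $\wt\alpha$ is \emph{deep} if it lies in the segment $\sigma(C)$ of a crossed strip of some thin curve $\kappa$, at distance more than the length $c$ of $\kappa$ from both ends of that segment. Deep points of $\wt\beta$ are defined in the same way.

The number $i(\alpha,\beta)$ counts crossing pairs of lifts $(\wt\alpha,\wt\beta)$ modulo $\pi_1(S)$. We begin with the pairs that meet at a deep point.

\begin{lem}\label{lem:deep}
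The number of crossing pairs which meet at a deep point of $\wt\alpha$ or of $\wt\beta$ is $\lesssim g^2\E(\alpha)\E(\beta)$.
\end{lem}

\begin{proof}
Suppose that $\wt\beta$ crosses $\wt\alpha$ and contains a deep point of $\sigma(C)$. We claim that $\wt\beta$ crosses $C$. If $h>0$, then $\wt\beta$ meets the interior of $C$ and is not parallel to it, so this is clear.

Let $h=0$ and suppose that $\wt\beta$ does not cross the line $C$. Then it leaves the segment $J=\wt\beta\cap C$ into the same side at both ends. If $J$ were longer than $c$, the ends of $J$ and $\gamma J$ would alternate along $C$. The four rays of $\wt\beta$ and $\gamma\wt\beta$ issuing from them are disjoint, so these two lifts would cross, whereas $\beta$ is simple. Thus $|J|\leq c$, and $J$ lies in the interior of $\sigma(C)$. It follows that $\wt\alpha\cap\wt\beta=J$ and that $\wt\beta$ stays on one side of $\wt\alpha$, a contradiction.

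It remains to count, for each thin $\kappa$, the pairs of lifts which cross a given strip $C$ and meet inside it. A segment $\sigma\subset C$ meets at most $(|\sigma|+|\sigma'|)/c+1$ of the translates $\gamma^k\sigma'$ of another segment. So the count is at most
$$
T(\alpha,\kappa)\,i(\beta,\kappa)+i(\alpha,\kappa)\,T(\beta,\kappa)+i(\alpha,\kappa)\,i(\beta,\kappa)\lesssim g\,\E(\alpha)\E(\beta)
$$
by Lemma \ref{lem:counts}. Now sum over the thin curves.
\end{proof}

To count the other pairs, we use the Voronoi decomposition of $\Phi$ with respect to $\Sigma$ \cite{MS}. A \emph{spoke} is a segment from a cone point to a vertex of its Voronoi cell. There are $O(g)$ spokes. They cut $\Phi$ into quadrilaterals, called \emph{kites}, one for each Voronoi edge. Along a spoke, the distance to $\Sigma$ is an arclength parameter.

\begin{lem}\label{lem:pieces}
The set of points of $\alpha$ which are not deep can be cut into $N(\alpha)\lesssim g^{7/2}\E(\alpha)+g$ arcs, each of which lifts into a single closed kite.
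\end{lem}

\begin{proof}
Since $\alpha$ is simple, the distinct saddle connections it contains have disjoint interiors, so there are $O(g)$ of them. Through the midpoint of each one, draw a short transverse segment which meets $\alpha$ nowhere else. Call these segments and the spokes \emph{transversals}. A \emph{mark} on a transversal is a passage of $\alpha$ through it which is transverse and occurs at a regular point.

Cutting $\alpha$ at all marks and all cone points leaves arcs that lift into closed kites. There is a mark between any two consecutive passages through cone points. By Lemma \ref{lem:counts}, the deep points cut $\alpha$ into $O(g^{3/2}\E(\alpha)+1)$ components. So it suffices to show that each transversal $e$ carries $O(g^{5/2}\E(\alpha)+1)$ marks that are not deep.

We may assume that $e$ carries at least three marks. Among any three consecutive ones, two pass through $e$ in the same direction. We call the arc of $\alpha$ between these two a \emph{window}. Lift a window to $W=[x,x']\subset\wt\alpha$, with $x$ on a lift $\wt e$ of $e$ and $x'$ on $\gamma\wt e$. The line $\wt\alpha$ meets $\wt e$ only once, and $W$ is shorter than a period, so $\gamma$ does not stabilize $\wt\alpha$. The \emph{type} of the window is the primitive curve $\kappa$ of which $\gamma$ represents a power. Let $C$ be the strip of $\kappa$ preserved by $\gamma$.

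\begin{claim}\label{claim:types}
The windows of $e$ have $O(g^2)$ types.
\end{claim}

\begin{proof}[Proof of claim]
Pull the strands of $\alpha$ slightly apart to make it embedded. If $e$ is a spoke, shorten it near its cone point and prolong it slightly at the other end, so that it meets the perturbed curve exactly at the marks. Now collapse $e$ to a point. The arcs between consecutive marks become non-trivial simple loops which are disjoint except at the base point. Up to orientation, they fall into at most $6g-3$ homotopy classes. Each $\gamma$ is conjugate to a product of at most two of these loops.
\end{proof}

\begin{claim}\label{claim:window}
The strip $C$ is crossed by $\wt\alpha$. The window $W$ has length at least $c/2$ and comes within $2c$ of $\sigma(C)$.
\end{claim}

\begin{proof}[Proof of claim]
The lines $\wt\alpha$ and $\gamma^{-1}\wt\alpha$ do not cross, and they pass through $\wt e$ in the same direction. Extend $\wt e$ to a complete geodesic. One of its endpoints is on the left of both lines and the other is on the right of both. Hence the arcs at infinity on the left of the two lines are strictly nested. It follows that $\gamma$ has a fixed point on each side of $\wt\alpha$, which means that $C$ is crossed.

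The points $x'$ and $\gamma x$ both lie on $\gamma\wt e$. They coincide if $e$ is not a spoke. If $e$ is a spoke, their distance is the difference between the distances from $x$ and $x'$ to the cone points. In both cases $d_0(x',\gamma x)\leq|W|$. So $\gamma$ moves each of $x$ and $x'$ by at most $2|W|$. This gives $c\leq2|W|$, and Lemma \ref{lem:entry} shows that $x$ and $x'$ are within $|W|$ of $C$.

Suppose that $W$ is at distance $D>0$ from $\sigma(C)$. The endpoint of $W$ farther from $\sigma(C)$ has an entry point at distance $D+|W|$. By Lemma \ref{lem:entry}, its distance to $C$ is at least $D+|W|-2c$. Therefore $D\leq2c$.
\end{proof}

In each component of the set of points that are not deep, group the marks on $e$ into consecutive triples, with at most two left over, and choose a window in each triple. These windows are disjoint and contain no deep point. We count those of a given type $\kappa$ using Claim \ref{claim:window}.

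If $\kappa$ is not thin, each window contributes at least $c/2$ to $U(\alpha,\kappa)$. If $\kappa$ is thin, each window comes within $2c$ of an end of a segment $\sigma(C)$, because it has no deep point. As the windows are disjoint and have length at least $c/2$, there are then $O(i(\alpha,\kappa))$ of them. In both cases, Lemma \ref{lem:counts} bounds their number by $O(\sqrt g\,\E(\alpha))$. Summing over the $O(g^2)$ types and adding the leftover marks completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Two closed kites in $\wt\Phi$ that meet have a common vertex. So one arc of $\alpha$ and one arc of $\beta$ from Lemma \ref{lem:pieces} account for at most $16$ pairs of lifts. Together with Lemma \ref{lem:deep}, this gives
$$
i(\alpha,\beta)\lesssim\big(g^{7/2}\E(\alpha)+g\big)\big(g^{7/2}\E(\beta)+g\big).
$$
The thin curves, the deep points and the quantities $T$ and $N$ depend only on $\Phi$. We are therefore free to estimate those of $\beta$ using $a_+=a_-=1$. In other words, we may replace $\E(\beta)$ by $\sqrt{2\el(\beta,X_0)}$.

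Any measured foliation is a limit of weighted simple closed curves that are not thin and whose weights tend to zero. In such a limit the additive terms disappear, so all measured foliations $F$ and $G$ satisfy
$$
i(F,G)^2\lesssim g^{14}\big(\el(F,X_-)+\el(F,X_+)\big)\el(G,X_0).
$$
The theorem follows from the second formula in \eqref{eq:kerckhoff}.
\end{proof}

By the first formula in \eqref{eq:kerckhoff}, we conclude that $\Delta(S)\leq7\log g+O(1)$ for closed surfaces.

\subsection{Surfaces with punctures}\label{sec:punctures}

If $p\geq2$, assign $\pm1$ to each puncture so that the sum is divisible by $3$. This defines a cyclic triple cover $\hat S$ of the filled-in surface, branched exactly over the punctures. It is closed of genus $\xi+1$. If $p=1$, then $g\geq1$, and we first pass to an unbranched double cover to obtain $\hat S$ of genus $2\xi+1$.

Integrable quadratic differentials on $S$ lift to holomorphic ones on $\hat S$, so Teichm\"uller maps lift to Teichm\"uller maps. The induced map $\teich(S)\to\teich(\hat S)$ thus preserves distances and geodesics, and
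$$
\Delta(S)\leq\Delta(\hat S)\leq7\log\xi+O(1).
$$
With the lower bound from Section \ref{sec:lower}, this proves Theorem \ref{thm:log}.

\end{document}
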